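\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\def\P{{\bf P}}
\def\E{{\bf E}}
\def\Q{{\bf Q}}
\def\tM{{\bf M}}
\def\cR{{\mathcal R}}
\def\cS{{\mathcal S}}
\def\cF{{\mathcal F}}
\def\d{\,\mathrm{d}}
\def\eps{\varepsilon}
\DeclareMathOperator{\gap}{gap}
\newcommand{\ind}[1]{\mathbf{1}_{#1}}

\title[Integers without close divisors]{\bf Integers conditioned on having no close divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Erd\H{o}s conjectured, and Maier and Tenenbaum proved, that almost every integer has two divisors $d<d'\le 2d$. We study the exceptional integers. We first show that the global minimum of a walk built from their prime factors is tight. We then prove that the number of exceptions up to $x$ has exact order $x(\ln x)^{-\beta}(\ln\ln x)^{-3/2}$, where $\beta=1-(1+\ln\ln3)/\ln 3=0.00415\ldots$ The previous upper bound was $x\exp(-c\sqrt{\ln\ln x})$. We also find the exponent of $\ln x$ when the ratio $2$ is replaced by $1+(\ln x)^{-\alpha}$.
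\end{abstract}

\keywords{Propinquity of divisors, exceptional set, global minimum, change of measure, ballot estimates.}

\maketitle

\section{Introduction: Problem and Results}

\subsection{Close divisors}
For an integer $n\ge2$, let
\[
\gap(n):=\min\{\ln (d'/d):\ d\mid n,\ d'\mid n,\ d<d'\},
\]
and set $\gap(1):=\infty$. For $\eta>0$, define
\[
\cR(\eta):=\{n\ge1:\gap(n)>\eta\},\qquad R(x,\eta):=\#\{n\le x: n\in\cR(\eta)\}.
\]
Thus $R(x,\ln 2)$ counts the integers up to $x$ with no pair of divisors $d<d'\le 2d$. Every divisor of an element of $\cR(\eta)$ belongs to $\cR(\eta)$.

Let $\omega(n)$ be the number of distinct prime factors of $n$, and $\omega(n,y)$ the number of those not exceeding $y$. For squarefree $n$, the quantities $\ln(d'/d)$ take $3^{\omega(n)}$ values in $[-\ln n,\ln n]$. Typically $\omega(n)\sim\ln\ln n$, and $\ln3>1$, so one expects some of these values to be very small. Erd\H{o}s \cite{Erd48} conjectured that $R(x,\ln2)=o(x)$, and this was proved by Maier and Tenenbaum \cite{MT84}. Their theorem and the earlier lower bound of Erd\H{o}s and Hall \cite{EH79} give $\gap(n)=(\ln n)^{1-\ln 3+o(1)}$ for almost all $n$.

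Our subject is the size of the exceptional set. To our knowledge, the best estimates are those of Stef \cite{Stef92}, reported in Tenenbaum's survey \cite{Ten13}:
\begin{equation}\label{stef}
\frac{x}{(\ln x)^{\beta+o(1)}}\le R(x,\ln 2)\lesssim x\,e^{-c\sqrt{\ln\ln x}},
\qquad \beta:=1-\frac{1+\ln\ln3}{\ln3}=0.00415\ldots
\end{equation}
They leave open whether $R(x,\ln 2)/x$ decays like a power of $\ln x$.

Several neighbouring questions are better understood. Raouj, Stef and Tenenbaum \cite{RST11} determined the typical value of $\gap(n)$ up to powers of $\ln\ln n$. Clusters of $k$ close divisors of a typical integer were studied by Ford, Green and Koukoulopoulos \cite{FGK23}, and recently in \cite{MS26,HZ26}. Ford \cite{Ford08} found the order of magnitude of the number of integers with a divisor in a prescribed interval $(y,2y]$. His answer contains a factor $(\ln\ln y)^{-3/2}$, which comes from a barrier condition on the prime factors.

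Our approach has parallels with the work of Chen, de Raph\'elis and Ma \cite{CRM24} on branching random walks. In their model the limit $W_\infty$ of the additive martingale has a tail of order $x^{-\kappa}$. They trace the event $\{W_\infty>x\}$ back to the global minimum of the walk, by showing that moments of order larger than $\kappa$ are under control on a suitable truncating event. They then tilt the measure and decompose the path at the minimum. By analogy with their work, we attach to $n$ the global minimum
\[
\tM(n):=\inf_{y\ge2}\big(\ln\ln y-\omega(n,y)\ln3\big)<0,
\]
and we set
\[
H_x(n):=|\tM(n)|+|\omega(n)\ln3-\ln\ln x|.
\]
For a typical $n\le x$, both terms have order $\ln\ln x$. Our first theorem controls them on the exceptional set.

\begin{thm}\label{thmMin}
For every $\eta>0$ there is a constant $C_\eta$ such that, for all $x\ge16$ and $z\ge0$,
\[
\#\{n\le x:\ n\in\cR(\eta),\ H_x(n)\ge z\}\le C_\eta\, e^{-z/250}\,\frac{x}{(\ln x)^{\beta}(\ln\ln x)^{3/2}}.
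\]
\end{thm}

The case $z=0$ is sharp. This gives our main result, which closes the gap in \eqref{stef}.

\begin{thm}\label{thmOrder}
For every fixed $\eta>0$, in particular for $\eta=\ln2$, and for all $x\ge16$,
\[
R(x,\eta)\asymp_\eta\frac{x}{(\ln x)^{\beta}(\ln\ln x)^{3/2}}.
\]
\end{thm}

\begin{rem}
Choose $n\le x$ uniformly and condition on $n\in\cR(\eta)$. By the two theorems, $\tM(n)$ and $\omega(n)-(\ln\ln x)/\ln3$ have exponential tails, uniformly in $x$. Since $\eta$ is arbitrary, Theorem \ref{thmOrder} also covers the version with $d<d'<2d$. We do not obtain an asymptotic formula for $R(x,\eta)$.
\end{rem}

The same moment bound applies to shrinking windows, down to the threshold of \cite{EH79,MT84}. Write $I(\lambda):=\lambda\ln\lambda-\lambda+1$, so that $\beta=I(1/\ln3)$.

\begin{thm}\label{thmShrink}
For every fixed $\alpha\in(0,\ln3-1)$, as $x\to\infty$,
\[
R\big(x,(\ln x)^{-\alpha}\big)=x\,(\ln x)^{-I\left(\frac{1+\alpha}{\ln3}\right)+o(1)}.
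\]
\end{thm}

\begin{rem}
Our moment bound resembles that of \cite{CRM24}. The additive martingale corresponds to a normalized $L^2$ norm $W_k$ of the distribution of $\ln(d'/d)$, and $\kappa$ corresponds to $\theta=(\ln\ln3)/\ln3$. The truncating event is the absence of close divisors itself.

The idea that a new prime creates close divisors with a probability bounded below through such an $L^2$ norm is due to Maier and Tenenbaum \cite{MT84}. The mechanism behind the exponent $3/2$ is that of \cite{Ford08}. The new ingredient is Lemma \ref{lemHigh}. It shows that this probability compensates for the growth of $W_k^\gamma$, for an explicit $\gamma>\theta$.
\end{rem}

We write $f\lesssim g$ when $f\le Cg$ for a constant $C$, which is absolute unless subscripts indicate otherwise, and $f\asymp g$ when $f\lesssim g\lesssim f$. The letter $p$ denotes a prime.

Section \ref{secModel} sets up a Poisson model for the prime factors and collects the random walk estimates that we need. Theorem \ref{thmMin} is proved in Section \ref{secMin}, and Theorems \ref{thmOrder} and \ref{thmShrink} in Section \ref{secRest}. The two lemmas of Section \ref{secModel} are proved in the appendix.

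\section{Poisson Model and Change of Measure}\label{secModel}

Let $0<\lambda\le 1$. Under $\P_\lambda$, let $s_1<s_2<\cdots$ be the points of a Poisson process of rate $\lambda$ on $(0,\infty)$, and let $N_T$ be the number of points in $(0,T]$. Set $s_0:=0$, $\cF_k:=\sigma(s_1,\dots,s_k)$ and
\[
a_k:=e^{s_k},\qquad V_k:=s_k-k\ln3,\qquad M_k:=\min_{0\le j\le k}V_j .
\]
The $a_k$ model the logarithms of the prime factors. Note that $e^{-V_k}=3^k/a_k$ and $V_{k+1}\ge V_k-\ln3$. The ratios $a_{k+1}/a_k$ are i.i.d. with density
\[
w(t):=\lambda t^{-1-\lambda}\ind{\{t>1\}},\qquad\text{and}\qquad \E_\lambda[(a_k/a_{k+1})^m]=\frac{\lambda}{\lambda+m}\quad(m\ge0).
\]

A family $(b_1,\dots,b_k)$ is \emph{$\eps$-separated} if $|\sum_i\xi_ib_i|>\eps$ for every nonzero $\xi\in\{-1,0,1\}^k$. Let $\cS_k=\cS_k(\eps)$ be the event that $(a_1,\dots,a_k)$ is $\eps$-separated. Then
\begin{equation}\label{defD}
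\cS_{k+1}=\cS_k\cap\{a_{k+1}\notin D_k\},\qquad
D_k:=\bigcup_{\xi\in\{-1,0,1\}^k}\Big(\sum_{i=1}^k\xi_ia_i+[-\eps,\eps]\Big).
\end{equation}
The set $D_k$ has Lebesgue measure at most $2\eps3^k$.

The integers correspond to $\P_1$. For every $k$,
\begin{equation}\label{RN}
\frac{\d\P_1}{\d\P_\lambda}\Big|_{\cF_k}=\lambda^{-k}e^{-(1-\lambda)s_k}.
\end{equation}
We mostly use
\[
\lambda_*:=\frac1{\ln3}=0.91023\ldots,\qquad \Q:=\P_{\lambda_*},\qquad \theta:=\frac{\ln\ln3}{\ln3}=0.08560\ldots
\]
Under $\Q$, the walk $(V_k)$ is centred with finite variance. Since $\beta=1-\lambda_*-\theta$, we have
\begin{equation}\label{RN2}
\lambda_*^{-k}e^{-(1-\lambda_*)T}=e^{-\beta T}e^{-\theta(T-k\ln3)}.
\end{equation}

\subsection{Random walk estimates.}
We use two classical facts, valid for every non-degenerate centred random walk with finite variance; see \cite{AS10} or \cite[Appendix A]{Shi15}. First, for all $n\ge0$ and $z,h\ge0$,
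\begin{equation}\label{ballotUp}
\Q(M_n\ge-z,\ V_n\le-z+h)\lesssim(1+z)(1+h)^2(1+n)^{-3/2}.
\end{equation}
Second, there is a constant $K_0>0$ such that, for all large $n$,
\begin{equation}\label{ballotLow}
\Q(M_n\ge0,\ V_n\le K_0)\gtrsim n^{-3/2}.
\end{equation}
Summing \eqref{ballotUp} over integer $h$ gives, for $b,K>0$,
\begin{equation}\label{ballotExp}
\E_\Q[e^{-bV_n};M_n\ge-K]\lesssim_{b,K}(1+n)^{-3/2}.
\end{equation}
We also record the elementary bound
\begin{equation}\label{conv}
\sum_{j=0}^n(1+j)^{-3/2}(1+n-j)^{-3/2}\lesssim(1+n)^{-3/2}.
\end{equation}

Let $A_n(K):=\{M_n\ge-K,\ V_n\le K\}$. By \eqref{ballotUp}, $\Q(A_n(K))\lesssim_K n^{-3/2}$.

\begin{lem}\label{lemRW}
Let $K>0$ and $n\ge1$. For each $j\ge0$, let $g_j\ge0$ be an $\cF_j$-measurable random function with $\int_0^\infty g_j(t)\d t\le3^j$. Then
\[
\sum_{j=0}^{n-1}\E_\Q[g_j(a_{j+1});A_n(K)]\lesssim_K n^{-3/2},
\qquad
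\sum_{j=0}^{n-1}\E_\Q[(a_j/a_n)^2;A_n(K)]\lesssim_K n^{-3/2}.
\]
\end{lem}

\subsection{From integers to the Poisson model.}
By the prime number theorem, there are constants $B$ and $c_1>0$ such that
\begin{equation}\label{PNT}
\ell(y):=\sum_{p\le y}\frac1p=\ln\ln y+B+O\big(e^{-c_1\sqrt{\ln y}}\big),\qquad y\ge2.
\end{equation}

\begin{lem}\label{lemTransfer}
There is an absolute constant $C_0$ with the following property. Let $\eta>0$, and suppose that
\begin{equation}\label{condy}
\ln y\ge C_0\big(\eta+(1+|\ln\eta|)^2\big)\quad\text{and}\quad x\ge y^{10}.
\end{equation}
Set $L:=e^{\ell(y)-B}\asymp\ln y$, $T:=\ell(x)-\ell(y)$ and $T':=\ell(x^{1/10})-\ell(y)$. Then, for $0\le\delta\le1/4$,
\begin{equation}\label{transUp}
\sum_{n\le x,\ n\in\cR(\eta)}e^{\delta H_x(n)}\lesssim x(\ln y)^2\,
\E_1\Big[e^{-\delta M_{N_T}+\delta|T-N_T\ln3|};\ \cS_{N_T}\big(\tfrac{\eta}{2L}\big)\Big].
\end{equation}
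Moreover,
\begin{equation}\label{transLow}
R(x,\eta)\gtrsim\frac{x}{\ln y}\,\P_1\Big(\cS_{N_{T'}}\big(\tfrac{2\eta}{L}\big)\Big).
\end{equation}
\end{lem}

\section{Proof of Theorem \ref{thmMin}}\label{secMin}

Fix $\eps\in(0,1]$. Define even probability densities by $f_0:=\frac1{2\eps}\ind{[-\eps,\eps]}$ and
\[
f_k(t):=\tfrac13\big(f_{k-1}(t-a_k)+f_{k-1}(t)+f_{k-1}(t+a_k)\big),\qquad k\ge1.
\]
Then $f_k$ is $\cF_k$-measurable and $\{f_k>0\}=D_k$. Set
\[
W_k:=3^k\int f_k^2,\qquad
\rho_k:=\frac{e^{-V_k}}{W_k}=\frac1{a_k\int f_k^2},\qquad
v_k:=\frac1{a_k^2}\int t^2f_{k-1}(t)\d t,
\]
where $v_k$ is defined for $k\ge1$. One may think of $\rho_k$ as the proportion of $[-a_k,a_k]$ covered by $D_k$. Let $r_k:=f_k*f_k$, which is again an even probability density. Expanding the squares gives
\begin{align}
W_{k+1}-W_k&=3^k\big(\tfrac43r_k(a_{k+1})+\tfrac23r_k(2a_{k+1})\big),\label{recW}\\
v_{k+1}&=\big(v_k+\tfrac23\big)(a_k/a_{k+1})^2.\label{recv}
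\end{align}
So $W_k$ is nondecreasing, and its increments have conditional mean at most $e^{-V_k}$. In this respect it behaves like an additive martingale seen along its spine.

Our key lemma bounds a moment of $W_k$ on the event $\cS_k$.

\begin{lem}\label{lemHigh}
Let $\lambda\in[\frac9{10},1]$, and put
\[
\gamma=\gamma(\lambda):=\frac{3-2\lambda}{12},\qquad c_\lambda:=\frac{\gamma\lambda(3+\lambda)}9,\qquad
\Phi_k:=W_k^\gamma(1+c_\lambda\rho_kv_k)\ind{\cS_k}.
\]
Then $(\Phi_k)_{k\ge1}$ is a $\P_\lambda$-supermartingale. Moreover $\Phi_1\lesssim\eps^{-\gamma}$ and, for $k\ge1$,
\begin{equation}\label{PhiLow}
e^{-\gamma V_k}\ind{\cS_k}\le W_k^\gamma(1+\rho_k+\rho_kv_k)\ind{\cS_k}\lesssim\Phi_k .
\end{equation}
\end{lem}

What matters is that the order of this moment exceeds $\theta$:
\begin{equation}\label{margin}
\gamma(\lambda_*)=0.09829\ldots>\theta+\tfrac3{250}=0.09760\ldots
\end{equation}
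A decomposition at the minimum then yields the polynomial correction.

\begin{lem}\label{lemDecomp}
Let $b,\delta>0$ with $b+\delta<\gamma(\lambda_*)$. For all $n\ge0$,
\[
\E_\Q\big[e^{-\delta M_n-bV_n};\cS_n\big]\lesssim_{b,\delta,\eps}(1+n)^{-3/2}.
\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{thmMin} assuming Lemmas \ref{lemHigh} and \ref{lemDecomp}]
We may assume that $x$ is large in terms of $\eta$. Fix $y=y(\eta)$ satisfying \eqref{condy} and such that $\eps:=\eta/(2L)\le1$. Then $T=\ln\ln x+O_\eta(1)$. Let $\delta:=1/250$. By \eqref{transUp} and Markov's inequality, it suffices to show that
\begin{equation}\label{goal}
\sum_{k\ge0}J_k\lesssim_\eps e^{-\beta T}T^{-3/2},\qquad\text{where}\quad
J_k:=e^{\delta|y_k|}\,\E_1\big[e^{-\delta M_k};N_T=k,\ \cS_k\big]
\end{equation}
and $y_k:=T-k\ln3$.

On $\{s_k\le T\}=\{V_k\le y_k\}$, we have
\[
\P_1(N_T=k\mid\cF_k)=e^{-(T-s_k)}\le e^{-(1-\lambda_*)(T-s_k)}.
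\]
Hence, by \eqref{RN} and \eqref{RN2}, for any $b>0$,
\begin{align*}
J_k&\le e^{-\beta T}e^{\delta|y_k|-\theta y_k}\,\E_\Q\big[e^{-\delta M_k};V_k\le y_k,\ \cS_k\big]\\
&\le e^{-\beta T}e^{\delta|y_k|+(b-\theta)y_k}\,\E_\Q\big[e^{-\delta M_k-bV_k};\cS_k\big].
\end{align*}
Take $b=\theta-2\delta$ if $y_k\ge0$, and $b=\theta+2\delta$ if $y_k<0$. By \eqref{margin}, Lemma \ref{lemDecomp} applies in both cases, and
\[
J_k\lesssim_\eps e^{-\beta T}e^{-\delta|T-k\ln3|}(1+k)^{-3/2}.
\]
Summing over $k$ gives \eqref{goal}.
\end{proof}

\subsection{High moments on the separation event: proof of Lemma \ref{lemHigh}}

\begin{proof}[Proof of the bounds on $\Phi_k$]
We have $\frac13\int f_0^2\le\int f_1^2\le\int f_0^2=\frac1{2\eps}$ and $a_1\ge1$. Thus $W_1\le\frac3{2\eps}$, $\rho_1\le6$ and $v_1\le1$, which gives $\Phi_1\lesssim\eps^{-\gamma}$.

The first inequality in \eqref{PhiLow} holds because $e^{-\gamma V_k}=W_k^\gamma\rho_k^\gamma$. Since $c_\lambda\ge1/36$, the second will follow from
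\[
\rho_k\le12+\rho_kv_k.
\]
This is clear if $v_k\ge1$. If $v_k<1$, the second moment of $f_k$ is at most $\frac53a_k^2$, so $f_k$ gives mass at least $\frac7{12}$ to $[-2a_k,2a_k]$. By the Cauchy--Schwarz inequality, $(\frac7{12})^2\le4a_k\int f_k^2=4/\rho_k$. Hence $\rho_k\le12$.
\end{proof}

\begin{proof}[Proof of the supermartingale property]
Fix $k\ge1$ and work conditionally on $\cF_k$, on the event $\cS_k$. Write
\[
\rho:=\rho_k,\qquad v:=v_k,\qquad a:=a_{k+1}/a_k,\qquad u:=W_{k+1}/W_k-1\ge0.
\]
These quantities and the event $\cS_{k+1}$ are unchanged when $\eps$ and all the $a_i$ are multiplied by the same number. We may therefore normalize $a_k=1$. Then $a=a_{k+1}$ has density $w$, and $\int f_k^2=1/\rho$.

\smallskip
\underline{\textit{Step 1.}} We bound from below the probability of losing separation. Since $D_k\supset1+D_{k-1}$, it follows from \eqref{defD} and the Cauchy--Schwarz inequality that
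\[
\P_\lambda(\cS_{k+1}^c\mid\cF_k)\ge\int_0^\infty\ind{\{f_{k-1}(t)>0\}}w(1+t)\d t
\ge\frac{\big(\int_0^\infty f_{k-1}(t)\sqrt{w(1+t)}\d t\big)^2}{\int_0^\infty f_{k-1}(t)^2\d t}.
\]
As $W_{k-1}\le W_k$ and $f_{k-1}$ is even, the denominator is at most $\frac3{2\rho}$. As $\lambda\le1$, we have $\sqrt{w(1+t)}\ge\sqrt\lambda/(1+t)$ for $t>0$. So Jensen's inequality gives
\[
\int_0^\infty f_{k-1}(t)\sqrt{w(1+t)}\d t\ge\frac{\sqrt\lambda}2\int_{\mathbb R}\frac{f_{k-1}(t)}{1+|t|}\d t\ge\frac{\sqrt\lambda}{2(1+\sqrt v)}.
\]
Therefore
\begin{equation}\label{kill}
\P_\lambda(\cS_{k+1}^c\mid\cF_k)\ge\frac{\lambda\rho}{6(1+\sqrt v)^2}\ge\frac{\lambda\rho}{12(1+v)}.
\end{equation}

\smallskip
\underline{\textit{Step 2.}} We show that the mean relative growth of $W_k$ is also of order $\rho$:
\begin{equation}\label{growth}
\E_\lambda[u\mid\cF_k]\le\frac{\lambda\rho}3.
\end{equation}
By \eqref{recW}, $u=\rho\big(\frac43r_k(a)+\frac23r_k(2a)\big)$. Since $r_k$ is even,
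\[
\E_\lambda[u\mid\cF_k]=\lambda\rho\int_{\mathbb R}r_k\varphi,\qquad
\varphi(t):=\frac23|t|^{-1-\lambda}\ind{\{|t|>1\}}+\frac16\Big|\frac t2\Big|^{-1-\lambda}\ind{\{|t|>2\}}.
\]
Now $r_k$ is the convolution of $r_{k-1}$ with the law giving masses $\frac19,\frac29,\frac39,\frac29,\frac19$ to $-2,-1,0,1,2$. It is thus enough to check that, for every $t\notin\mathbb Z$,
\begin{equation}\label{five}
\varphi(t-2)+2\varphi(t-1)+3\varphi(t)+2\varphi(t+1)+\varphi(t+2)\le3.
\end{equation}
We have $1+\lambda\ge1.9$, while $2^{-1.9}<0.268$, $3^{-1.9}<0.125$ and $(3/2)^{-1.9}<0.463$. Hence $\varphi(t)$ is at most $0$, $\frac23$, $\frac7{20}$, $\frac16$ when $|t|$ lies in $(0,1)$, $(1,2)$, $(2,3)$, $(3,\infty)$ respectively. The values of $\varphi$ along $t+\mathbb Z$ are therefore dominated by the sequence
\[
\dots,\ \tfrac16,\ \tfrac16,\ \tfrac7{20},\ \tfrac23,\ 0,\ 0,\ \tfrac23,\ \tfrac7{20},\ \tfrac16,\ \tfrac16,\ \dots
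\]
Apply the weights $1,2,3,2,1$ to five consecutive terms, starting with a zero as the central term and moving outwards. The results are $\frac{141}{60},\frac{172}{60},\frac{173}{60},\frac{142}{60},\frac{101}{60}$, and then always $\frac{90}{60}$. This proves \eqref{five} and \eqref{growth}.

\smallskip
\underline{\textit{Step 3.}} The bound \eqref{kill} deteriorates when $v$ is large, and the term $c_\lambda\rho_kv_k$ in $\Phi_k$ corrects for this. We have $\rho_{k+1}=3\rho/(a(1+u))$. So, by \eqref{recv},
\[
(1+u)^\gamma\rho_{k+1}v_{k+1}\le\rho(3v+2)a^{-3}.
\]
Since also $(1+u)^\gamma\le1+\gamma u$, we get
\[
W_k^{-\gamma}\Phi_{k+1}\le\ind{\cS_{k+1}}+\gamma u+c_\lambda\rho(3v+2)a^{-3}.
\]
Put $h:=4\gamma(1+v)$. As $3-2\lambda=12\gamma$, we have
\[
\frac{\lambda(3v+2)}{3+\lambda}-v=\frac{3(1-h)}{3+\lambda}.
\]
Using \eqref{kill}, \eqref{growth} and $\E_\lambda[a^{-3}]=\lambda/(3+\lambda)$, we conclude that
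\begin{align*}
W_k^{-\gamma}\big(\E_\lambda[\Phi_{k+1}\mid\cF_k]-\Phi_k\big)
&\le-\frac{\lambda\rho}{12(1+v)}+\frac{\gamma\lambda\rho}3+c_\lambda\rho\,\frac{3(1-h)}{3+\lambda}\\
&=\frac{\gamma\lambda\rho}3\Big(2-h-\frac1h\Big)\le0.
\end{align*}
Outside $\cS_k$, both $\Phi_k$ and $\Phi_{k+1}$ vanish.
\end{proof}

\subsection{Decomposition at the global minimum: proof of Lemma \ref{lemDecomp}}

In this subsection $\lambda=\lambda_*$ and $\gamma=\gamma(\lambda_*)$. We approach the minimum through successive descents. For $k\ge1$, set
\[
\tau_0^k:=k,\qquad \tau^k_{m+1}:=\inf\{j>\tau_m^k:\ V_j<V_{\tau_m^k}-1\}.
\]
These stopping times are finite $\Q$-a.s.

\begin{proof}[Proof of Lemma \ref{lemDecomp}]
\underline{\textit{Step 1.}} We first treat a single descent. We claim that there is an absolute constant $C_1$, which we take to be a positive integer, such that for all $k,l\ge1$,
\begin{equation}\label{oneDescent}
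\E_\Q[\Phi_{k+l};\tau_1^k=k+l\mid\cF_k]\le C_1\Phi_k\,l^{-3/2}.
\end{equation}
Write $n:=k+l$. The sequence $(a_{k+j}/a_k)_{j\ge0}$ is a copy of $(a_j)_{j\ge0}$, independent of $\cF_k$. Let $A$ be the event $A_l(3)$ for this copy. Since the increments of $V$ are at least $-\ln3$, we have $\{\tau_1^k=n\}\subset A$.

By \eqref{recW}, $e^{V_k}(W_n-W_k)=\sum_{j=0}^{l-1}g_j(a_{k+j+1}/a_k)$, where
\[
g_j(t):=3^ja_k\big(\tfrac43r_{k+j}(a_kt)+\tfrac23r_{k+j}(2a_kt)\big),\qquad\int_0^\infty g_j=\tfrac56\,3^j.
\]
By subadditivity of $t\mapsto t^\gamma$ and the inequality $t^\gamma\le1+t$,
\[
W_n^\gamma\le W_k^\gamma+e^{-\gamma V_k}\big(1+e^{V_k}(W_n-W_k)\big).
\]
So the first bound of Lemma \ref{lemRW}, applied conditionally on $\cF_k$, gives
\[
\E_\Q[W_n^\gamma;A\mid\cF_k]\lesssim\big(W_k^\gamma+e^{-\gamma V_k}\big)l^{-3/2}.
\]
Next, on $A$ we have $W_n^\gamma\rho_n=W_n^{\gamma-1}e^{-V_n}\le e^3W_k^\gamma\rho_k$. By \eqref{recv}, $v_n\le v_k+\sum_{j=k}^{n-1}(a_j/a_n)^2$. So the second bound of Lemma \ref{lemRW} gives
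\[
\E_\Q[W_n^\gamma\rho_nv_n;A\mid\cF_k]\lesssim W_k^\gamma\rho_k(1+v_k)\,l^{-3/2}.
\]
Since $\cS_n\subset\cS_k$, the last two displays and \eqref{PhiLow} prove \eqref{oneDescent}.

\smallskip
\underline{\textit{Step 2.}} We now treat $m$ descents by isolating a long one, as is usual for heavy-tailed renewal processes. For $m,n\ge0$, let $u_m(n)$ be the least nonnegative constant such that
\[
\E_\Q[\Phi_{k+n};\tau_m^k=k+n\mid\cF_k]\le u_m(n)\Phi_k\quad\text{a.s., for every }k\ge1.
\]
By Lemma \ref{lemHigh}, $u_m(n)\le1$. Also $u_0(n)=0$ for $n\ge1$, and $u_m(0)=0$ for $m\ge1$. Put $U_m:=\sum_nu_m(n)$, so that $U_0\le1$.

Let $m,n\ge1$. If $\tau_m^k=k+n$, then $\tau_i^k-\tau_{i-1}^k\ge n/m$ for some $1\le i\le m$. Condition first at time $\tau_i^k$ and then at time $\tau_{i-1}^k$, and use \eqref{oneDescent}. The contribution of a given $i$ is then at most
\[
\sum_{j=0}^n\E_\Q[\Phi_{k+j};\tau_{i-1}^k=k+j\mid\cF_k]\sum_{n/m\le l\le n-j}C_1l^{-3/2}u_{m-i}(n-j-l).
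\]
The inner sum is at most $C_1(m/n)^{3/2}U_{m-i}$. The remaining sum over $j$ is at most $\Phi_k$, by optional stopping. Hence
\begin{equation}\label{recu}
u_m(n)\le C_1(m/n)^{3/2}\sum_{i=0}^{m-1}U_i.
\end{equation}
Let $n_0:=16C_1^2m^5$. We use $u_m(n)\le1$ for $n\le n_0$, and \eqref{recu} for $n>n_0$. This gives
\[
U_m\le n_0+2C_1m^{3/2}n_0^{-1/2}\sum_{i<m}U_i\le16C_1^2m^5+\tfrac12\max_{i<m}U_i.
\]
By induction, $U_m\le32C_1^2m^5$ for $m\ge1$. Inserting this into \eqref{recu}, we obtain
\begin{equation}\label{boundu}
u_m(n)\lesssim(1+m)^8(1+n)^{-3/2},\qquad m,n\ge0.
\end{equation}

\smallskip
\underline{\textit{Step 3.}} The case $n=0$ of the lemma is trivial, so let $n\ge1$. Write $\tau_m:=\tau_m^1$ and $\delta':=\gamma-b-\delta>0$. We split according to the events $\{\tau_m=j,\ \tau_{m+1}>n\}$, where $m\ge0$ and $1\le j\le n$.

On such an event, $V_j\le V_1-m\le s_1-m$ and $\min_{1\le i\le n}V_i\ge V_j-1$. In particular $M_n\ge V_j-1-s_1$. By \eqref{PhiLow}, it follows that
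\begin{align*}
e^{-\delta M_n-bV_n}\ind{\cS_n}
&\lesssim e^{\delta s_1}\,e^{\delta'V_j}\,e^{-\gamma V_j}\ind{\cS_j}\,e^{-b(V_n-V_j)}\\
&\lesssim e^{\gamma s_1}e^{-\delta'm}\,\Phi_j\,e^{-b(V_n-V_j)}.
\end{align*}
We apply \eqref{ballotExp} with $K=1$ after time $j$, and \eqref{boundu} between times $1$ and $j$. This yields
\[
\E_\Q\big[e^{-\delta M_n-bV_n};\cS_n\big]\lesssim_b\E_\Q[e^{\gamma s_1}\Phi_1]\sum_{m\ge0}(1+m)^8e^{-\delta'm}\sum_{j=1}^nj^{-3/2}(1+n-j)^{-3/2}.
\]
The expectation on the right is $O(\eps^{-\gamma})$, because $\gamma<\lambda_*$. The lemma now follows from \eqref{conv}.
\end{proof}

\section{Proofs of Theorems \ref{thmOrder} and \ref{thmShrink}}\label{secRest}

\subsection{Order of magnitude: proof of Theorem \ref{thmOrder}.}

\begin{proof}[Proof of Theorem \ref{thmOrder}]
The upper bound is Theorem \ref{thmMin} with $z=0$. For the lower bound we may assume that $x$ is large in terms of $\eta$, since $R(x,\eta)\ge1$.

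Let $A_n:=A_n(K_0)$. By \eqref{ballotLow}, $\Q(A_n)\gtrsim n^{-3/2}$ for large $n$. By \eqref{defD} and Lemma \ref{lemRW} with $g_j=\frac1{2\eps}\ind{D_j}$,
\[
\Q\big(A_n\setminus\cS_n(\eps)\big)\le\sum_{j=0}^{n-1}\Q(a_{j+1}\in D_j,\ A_n)\lesssim\eps\,n^{-3/2}.
\]
So there is an absolute $\eps_0>0$ such that $\Q(A_n\cap\cS_n(\eps_0))\gtrsim n^{-3/2}$ for large $n$.

Fix $y=y(\eta)$ satisfying \eqref{condy} and such that $2\eta/L\le\eps_0$. Then $T'=\ln\ln x+O_\eta(1)$. Take $n:=\lceil(T'+K_0)/\ln3\rceil$. On $A_n$ we have $T'\le s_n\le T'+O(1)$. Hence $N_{T'}\le n$ on this event, and by \eqref{RN2} the density \eqref{RN} with $\lambda=\lambda_*$ and $k=n$ has order $e^{-\beta T'}$ there. Therefore
\[
\P_1\big(\cS_{N_{T'}}(2\eta/L)\big)\ge\P_1\big(A_n\cap\cS_n(\eps_0)\big)\gtrsim e^{-\beta T'}(T')^{-3/2}.
\]
The lower bound follows from \eqref{transLow}.
\end{proof}

\subsection{Shrinking windows: proof of Theorem \ref{thmShrink}.}

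\begin{proof}[Proof of Theorem \ref{thmShrink}]
Let $\lambda:=(1+\alpha)/\ln3\in(\lambda_*,1)$. We apply Lemma \ref{lemTransfer} with $\eta=(\ln x)^{-\alpha}$, $\ln y=(\ln\ln x)^3$ and $\delta=0$. Then $T\sim T'\sim\ln\ln x$ and $L=(\ln x)^{o(1)}$. So it suffices to prove that, as $T\to\infty$,
\[
\P_1\big(\cS_{N_T}(\eps)\big)=e^{-(I(\lambda)+o(1))T}\qquad\text{whenever }\eps=e^{-(\alpha+o(1))T}.
\]

For the upper bound, let $n:=\lfloor\lambda T\rfloor$. Chernoff's inequality gives $\P_1(N_T<n)\le e^{-I(\lambda)T}$. Since $\lambda\ge\frac9{10}$, we have $1-\lambda\le\gamma:=\gamma(\lambda)$. Thus, by \eqref{RN},
\begin{align*}
\P_1(N_T\ge n,\ \cS_n)&=\lambda^{-n}e^{-(1-\lambda)T}\,\E_\lambda\big[e^{(1-\lambda)(T-s_n)};s_n\le T,\ \cS_n\big]\\
&\le e^{-I(\lambda)T}\,\E_\lambda\big[e^{\gamma(T-s_n)};\cS_n\big].
\end{align*}
Now $T-s_n=-\alpha T-V_n+O(1)$. By Lemma \ref{lemHigh}, the last expectation is $\lesssim(\eps e^{\alpha T})^{-\gamma}=e^{o(T)}$.

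For the lower bound, fix $\mu\in(\lambda_*,\lambda)$ and $\alpha'\in(\mu\ln3-1,\alpha)$. With $\P_\mu$-probability tending to one, $\sup_{t\le T}|N_t-\mu t|\le T^{2/3}$. On this event, for large $T$, we have $N_T\le T$ and $M_{N_T}\ge-\alpha'T$. Also $\P_\mu(a_{j+1}\in D_j\mid\cF_j)\le2\eps e^{-V_j}$, so
\[
\sum_{0\le j\le T}\P_\mu(a_{j+1}\in D_j,\ V_j\ge-\alpha'T)\le2(T+1)\eps e^{\alpha'T}\longrightarrow0.
\]
Hence $\P_\mu(\cS_{N_T},\ |N_T-\mu T|\le T^{2/3})\to1$. For the process restricted to $(0,T]$, the density of $\P_1$ with respect to $\P_\mu$ is $\mu^{-N_T}e^{-(1-\mu)T}$. It follows that $\P_1(\cS_{N_T})\ge e^{-(I(\mu)+o(1))T}$. Letting $\mu\uparrow\lambda$ finishes the proof.
\end{proof}

\appendix

\section{Proofs of Lemmas in Section \ref{secModel}}

\subsection{Long excursions: proof of Lemma \ref{lemRW}.}

\begin{proof}[Proof of Lemma \ref{lemRW}]
Constants may depend on $K$. Let $0\le j<n$. By \eqref{ballotUp}, applied after time $j+1$,
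\[
\Q(A_n(K)\mid\cF_{j+1})\lesssim\ind{\{M_j\ge-K\}}(1+K+V_j)\Big(1+\ln\frac{a_{j+1}}{a_j}\Big)(n-j)^{-3/2}.
\]
Given $\cF_j$, the variable $a_{j+1}$ has density $a_j^{-1}w(\cdot/a_j)$, and $w(t)(1+\ln t)\le1$. Hence
\[
\E_\Q\Big[g_j(a_{j+1})\Big(1+\ln\frac{a_{j+1}}{a_j}\Big)\,\Big|\,\cF_j\Big]\le\frac{3^j}{a_j}=e^{-V_j}.
\]
Together with \eqref{ballotExp}, this gives
\[
\E_\Q[g_j(a_{j+1});A_n(K)]\lesssim(n-j)^{-3/2}\,\E_\Q[e^{-V_j/2};M_j\ge-K]\lesssim(n-j)^{-3/2}(1+j)^{-3/2}.
\]
The first bound follows from \eqref{conv}.

On $A_n(K)$ we have $M_j\ge-K$ and $V_j\le K+(n-j)\ln3$. The ratio $a_j/a_n$ is independent of $\cF_j$, and its second moment is at most $3^{-(n-j)}$. So \eqref{ballotUp} gives
\[
\E_\Q[(a_j/a_n)^2;A_n(K)]\lesssim(1+n-j)^2\,3^{-(n-j)}(1+j)^{-3/2}.
\]
Summing over $j$ gives the second bound.
\end{proof}

\subsection{Comparison with the primes: proof of Lemma \ref{lemTransfer}.}
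The passages between ordinary and logarithmic averages in Steps 2 and 3 are standard; compare \cite[Chapter 0]{HT88} and \cite[Section 2]{FKT24}.

\begin{proof}[Proof of Lemma \ref{lemTransfer}]
\underline{\textit{Step 1.}} We couple the model with the primes. For $t>0$, let $p(t)$ be the prime $p$ such that $\ell(p)-1/p<t\le\ell(p)$. Set
\[
p_k:=p(\ell(y)+s_k),\qquad{\bf n}:=\prod_{k\le N_T}p_k .
\]
Let $\mathcal N$ be the set of squarefree integers with all prime factors in $(y,x]$. Under $\P_1$, the primes $p\in(y,x]$ occur in ${\bf n}$ with independent Poisson multiplicities of means $1/p$. Thus
\begin{equation}\label{lawn}
\P_1({\bf n}=m)=e^{-T}/m\quad(m\in\mathcal N),\qquad e^T\asymp\ln x/\ln y .
\end{equation}
By \eqref{PNT}, for some $c_2>0$,
\begin{equation}\label{displ}
|\ln p_k-La_k|\lesssim e^{-2c_2\sqrt{La_k}}\lesssim\frac{e^{-c_2\sqrt L}}{La_k}.
\end{equation}
In particular $a_k\le\ln p_k\le2La_k$ when $C_0$ is large.

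Suppose that one of the families $(\ln p_k)_{k\le N_T}$ and $(La_k)_{k\le N_T}$ is $\eta$-separated. The $2^k$ subset sums of its first $k$ terms lie in $[0,2kLa_k]$ and are more than $\eta$ apart. Hence $La_k\ge\eta(2^k-1)/(2k)$. By \eqref{displ} and \eqref{condy}, if $C_0$ is large enough,
\[
\sum_{k\le N_T}|\ln p_k-La_k|=O\big(\eta^{-1}e^{-c_2\sqrt L}\big)\le\eta/2.
\]
The family $(\ln p_k)_{k\le N_T}$ is $\eta$-separated exactly when ${\bf n}\in\mathcal N\cap\cR(\eta)$. We deduce that
\begin{equation}\label{sandwich}
\cS_{N_T}\big(\tfrac{2\eta}L\big)\subset\{{\bf n}\in\mathcal N\cap\cR(\eta)\}\subset\cS_{N_T}\big(\tfrac{\eta}{2L}\big).
\end{equation}

\smallskip
\underline{\textit{Step 2.}} We prove \eqref{transUp}. Let $F(n):=\ind{\cR(\eta)}(n)e^{\delta H_x(n)}$. For coprime $q$ and $m$, we have $H_x(qm)\le H_x(m)+2\omega(q)\ln3$. Since $\delta\le1/4$, it follows that $F(qm)\le2^{\omega(q)}F(m)$. We use the inequality $\ln x\le x/n+\sum_{p^\nu\|n}\ln p^\nu$ and Chebyshev's bound to get
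\[
\ln x\sum_{n\le x}F(n)\le x\sum_{n\le x}\frac{F(n)}n+2\sum_{m\le x}F(m)\sum_{p^\nu\le x/m}\ln p^\nu\lesssim x\sum_{n\le x}\frac{F(n)}n.
\]
Write $n=qm$, where $m$ is the product of the primes $p>y$ that divide $n$ exactly once. The sum of $2^{\omega(q)}/q$ over all possible $q$ is at most
\[
\prod_{p\le y}\Big(1+\frac2{p-1}\Big)\prod_{p>y}\Big(1+\frac2{p(p-1)}\Big)\lesssim(\ln y)^2.
\]
Hence, by \eqref{lawn},
\[
\sum_{n\le x}F(n)\lesssim\frac{x(\ln y)^2}{\ln x}\sum_{m\in\mathcal N}\frac{F(m)}m\lesssim x\ln y\ \E_1[F({\bf n});{\bf n}\in\mathcal N].
\]
When ${\bf n}\in\mathcal N$, we have $\omega({\bf n})=N_T$. We also have $\tM({\bf n})\ge M_{N_T}-1$, because $\ln\ln p_k\ge s_k$. Since $\ln\ln x=T+\ln\ln y+O(1)$, this gives
\[
H_x({\bf n})\le-M_{N_T}+|T-N_T\ln3|+\ln\ln y+O(1).
\]
Together with the second inclusion in \eqref{sandwich}, this proves \eqref{transUp}.

\smallskip
\underline{\textit{Step 3.}} We prove \eqref{transLow}. Apply Step 1 with $x^{1/10}$ in place of $x$, and let $\mathcal N'$ be the corresponding set of squarefree integers. By \eqref{lawn} and \eqref{sandwich},
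\[
\Sigma:=\sum_{m\in\mathcal N'\cap\cR(\eta)}\frac1m\gtrsim\frac{\ln x}{\ln y}\,\P_1\Big(\cS_{N_{T'}}\big(\tfrac{2\eta}L\big)\Big).
\]
The set $\mathcal N'\cap\cR(\eta)$ is closed under taking divisors. So, by Mertens' estimate,
\[
\sum_{m\in\mathcal N'\cap\cR(\eta)}\frac{\ln m}m\le\Sigma\sum_{p\le x^{1/10}}\frac{\ln p}p\le\frac{\ln x}6\,\Sigma.
\]
Thus at least half of $\Sigma$ comes from integers $m\le x^{1/3}$. For such an $m$ and any prime $p\in(\sqrt x,x/m]$, we have $p/m>x^{1/6}>e^\eta$, and therefore $mp\in\cR(\eta)$. There are $\gtrsim x/(m\ln x)$ such primes, and distinct pairs $(m,p)$ give distinct products. Hence $R(x,\eta)\gtrsim x\Sigma/\ln x$, which proves \eqref{transLow}.
\end{proof}

\begin{thebibliography}{CRM24}

\bibitem[AS10]{AS10} E. A\"id\'ekon and Z. Shi. Weak convergence for the minimal position in a branching random walk: a simple proof. \emph{Period. Math. Hungar.} 61 (2010), 43--54.

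\bibitem[CRM24]{CRM24} X. Chen, L. de Raph\'elis and H. Ma. Branching random walk conditioned on large martingale limit. arXiv:2408.05538, 2024.

\bibitem[Erd48]{Erd48} P. Erd\H{o}s. On the density of some sequences of integers. \emph{Bull. Amer. Math. Soc.} 54 (1948), 685--692.

\bibitem[EH79]{EH79} P. Erd\H{o}s and R. R. Hall. The propinquity of divisors. \emph{Bull. London Math. Soc.} 11 (1979), 304--307.

\bibitem[For08]{Ford08} K. Ford. The distribution of integers with a divisor in a given interval. \emph{Ann. of Math.} 168 (2008), 367--433.

\bibitem[FGK23]{FGK23} K. Ford, B. Green and D. Koukoulopoulos. Equal sums in random sets and the concentration of divisors. \emph{Invent. Math.} 232 (2023), 1027--1160.

\bibitem[FKT24]{FKT24} K. Ford, D. Koukoulopoulos and T. Tao. A lower bound on the mean value of the Erd\H{o}s--Hooley Delta function. \emph{Proc. London Math. Soc.} 129 (2024); arXiv:2308.11987.

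\bibitem[HT88]{HT88} R. R. Hall and G. Tenenbaum. \emph{Divisors}. Cambridge Tracts in Mathematics 90, Cambridge University Press, 1988.

\bibitem[HZ26]{HZ26} J. Hou and H. Zhao. Equal subset sums and close divisors. arXiv:2609.26014, 2026.

\bibitem[MT84]{MT84} H. Maier and G. Tenenbaum. On the set of divisors of an integer. \emph{Invent. Math.} 76 (1984), 121--128.

\bibitem[MS26]{MS26} Y. Mao and Y. Song. Close divisors of typical integers: the Ford--Green--Koukoulopoulos conjecture. arXiv:2609.22296, 2026.

\bibitem[RST11]{RST11} A. Raouj, A. Stef and G. Tenenbaum. Mesures quadratiques de la proximit\'e des diviseurs. \emph{Math. Proc. Cambridge Philos. Soc.} 150 (2011), 73--96.

\bibitem[Shi15]{Shi15} Z. Shi. \emph{Branching Random Walks}. Lecture Notes in Mathematics 2151, Springer, 2015.

\bibitem[Ste92]{Stef92} A. Stef. \emph{L'ensemble exceptionnel dans la conjecture d'Erd\H{o}s concernant la proximit\'e des diviseurs}. Th\`ese de doctorat, Universit\'e Nancy 1, 1992.

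\bibitem[Ten13]{Ten13} G. Tenenbaum. Some of Erd\H{o}s' unconventional problems in number theory, thirty-four years later. In \emph{Erd\H{o}s Centennial}, Bolyai Soc. Math. Stud. 25, 2013, 651--681.

\end{thebibliography}

\end{document}
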